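\documentclass[11pt]{article}
\usepackage[margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Sn}{\mathbb S_n}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
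\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}

\title{Stabilizer Orbits in Lubin--Tate Space\\and Uniform Mordell--Lang at Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The primes of the Lubin--Tate ring invariant under an open subgroup of the Morava stabilizer group were recently shown to be the height ideals. We prove a stronger statement in which no invariance is assumed. Outside finitely many special subvarieties, an arbitrary closed subset of Lubin--Tate space meets the orbit of a point in a finite set, provided that the point is nonconstant in characteristic $p$. The size of this set is bounded independently of the orbit and uniformly in families. This holds at every height and prime, in equal and in mixed characteristic, and the condition on the point cannot be dropped. In particular, the Zariski closure of any subset of such an orbit is a finite union of points and special subvarieties. At prime height, for each proper ideal $I$ containing $p$ there is an $N$ such that the translates of $I$ by \emph{any} $N$ elements, distinct modulo the center, generate an ideal whose radical is a height ideal.

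The proof starts by computing the monodromy of the Dieudonn\'e module along an arbitrary curve. In characteristic $p$ we play this monodromy against the Serre--Tate expansion of a point, which is constant along its orbit. In characteristic zero we use an argument of Ax--Schanuel type.
\end{abstract}

\tableofcontents

\section{Statement and plan of the proof}

Throughout, $p$ is any prime, $n\ge2$, and $k$ is an algebraically closed field of characteristic $p$. Write $W=W(k)$ and $L_0=W[1/p]$, let $H_s$ be the Honda formal group of height $s$ over $k$, and set
\[
D=\End(H_n)[1/p],\qquad \Sn=\Aut(H_n),\qquad R=W[[u]]=W[[u_1,\dots,u_{n-1}]].
\]
The height ideals of the Lubin--Tate ring $R$ are $I_0=0$ and $I_s=(p,u_1,\dots,u_{s-1})$ for $1\le s\le n$.

A \emph{base ring} is a complete Noetherian local $W$-algebra with residue field $k$, and a \emph{base domain} is one that is a domain. Maps between them are local $W$-algebra maps. A point $x\in\cM(B)=\Hom(R,B)$ is a deformation $X_x$ of $H_n$. The group $\Sn$ acts on points by changing the marking, and we write $gx=x\circ g^*$. When $B$ is a domain, let $s_x$ be the largest $s$ with $x(I_s)=0$, and put
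\[
E_x=\End(X_x)[1/p]\subset D.
\]
The stabilizer of $x$ lies in $E_x^\times$. An endomorphism of $H_n$ lifts exactly over a closed subscheme of $\Spec R$, so $s_x$ and $E_x$ depend only on $\fp=\ker x$. We also denote them by $s_\fp$ and $E_\fp$. Lemma \ref{lem:dim} shows that
\begin{equation}\label{eq:dim}
\dim R/\fp\le\frac{n-s_\fp}{[E_\fp:\Qp]}.
\end{equation}

\begin{definition}
A prime $\fp\subset R$ is \emph{special} if equality holds in \eqref{eq:dim}. For a base ring $T$, a prime $\fP\subset T[[u]]$ is \emph{special} if $\fp=\fP\cap R$ is special and $\fP$ is minimal over the ideal generated by $\fp$ and $\fP\cap T$. We then call $V(\fP)$ a special subvariety.

A point $x$ over a base domain $B$ is \emph{moving} if the formal group $X_x$ has height less than $n$ at some point of $\Spec B/p$.
\end{definition}

The special primes with $E_\fp=\Qp$ are exactly the $I_s$. Other examples are the deformation spaces of formal $\cO_F$-modules, for subfields $F\subset D$, and their height strata. In characteristic $p$ every point other than $u=0$ is moving.

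Given $b:T\to B$ and $y\in\cM(B)$, with $B$ a domain, we write $(b,y)$ both for the resulting map $T[[u]]\to B$ and for its kernel.

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge2$ and let $p$ be any prime.
\begin{enumerate}
\item Let $T$ be a base ring and let $Z\subset\Spec T[[u]]$ be closed. There are an integer $N$ and finitely many special subvarieties $Z_1,\dots,Z_c\subset Z$ such that, for every base domain $B$, every $b:T\to B$ and every moving $x\in\cM(B)$,
\[
\#\bigl\{y\in\Sn x:\ (b,y)\in Z\smallsetminus(Z_1\cup\dots\cup Z_c)\bigr\}\le N.
\]
\item Let $x\in\cM(B)$ be moving and let $\Sigma\subset\Sn$ be any subset. The Zariski closure of the sections $gx$, $g\in\Sigma$, in $\Spec B[[u]]$ is a finite union of such sections and of special subvarieties.
\item Let $I\subset R$ be a proper ideal containing $p$, and let $s$ be minimal with $I\subset I_s$. Then
\[
\sqrt{\textstyle\sum_{g\in\Sigma}g^*I}=I_s
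\]
for every subset $\Sigma\subset\Sn$ such that $\Qp^\times\Sigma$ is Zariski dense in $D$. If $n$ is prime, there is an integer $N(I)$ such that this equality holds for every $\Sigma$ with at least $N(I)$ elements modulo $\Zp^\times$.
\end{enumerate}
\end{theorem}

The closest earlier result is that the $I_s$ are the only primes stable under an open subgroup of $\Sn$. This answers a question of Chai \cite{Ch96}. It was proved by Ma \cite{Ma} and in a preprint of OpenAI \cite{OpenAI}, and Ma reports an independent proof by Ningyi Li. By Barthel--Heard--Naumann \cite{BHN} it implies the Hovey--Strickland conjecture. That classification concerns subvarieties containing the whole orbit of an open subgroup. Theorem \ref{thm:main} describes how an arbitrary subvariety meets an orbit, and at prime height it replaces the open subgroup by an arbitrary set of fixed finite size. We do not use the classification, and we recover it in Section \ref{sec:end}. There we also show that neither the special subvarieties nor the word ``moving'' can be removed. The proof does not give an explicit value of $N$.

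The argument has five steps.

\begin{enumerate}[label=(\arabic*)]
\item \emph{Fiber powers.} If part (1) fails, some nonspecial subvariety contains arbitrarily many general points of a single orbit. We take the Zariski closures of the resulting tuples. The use of fiber powers to obtain uniformity goes back to Caporaso--Harris--Mazur \cite{CHM}.

\item \emph{Monodromy along a curve.} For a moving point $x$ over $k[[t]]$, we show that the adjoint monodromy algebra of the Dieudonn\'e module is the derived algebra of the centralizer of $E_x$. This is an equal-characteristic counterpart of a theorem of Serre \cite{Serre}. An argument of de Jong \cite{dJ98} and Tsuzuki \cite{Tsu} turns it into an irreducibility statement for Serre--Tate groups. Monodromy and rigidity are combined in a related way in \cite{DvH}.

\item \emph{The special fiber.} All points of an orbit have the same Taylor expansion in Serre--Tate coordinates. Hence the completions of the subvariety at these points have an excess intersection. Monodromy moves the completions independently, and the excess survives only if they contain a formal subgroup. Differentiating points in this way follows the proofs of Mordell--Lang over function fields \cite{AV,Bui,Hru}.

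\item \emph{Mixed characteristic.} Points of one orbit have isomorphic filtered connections. We adapt the method of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} to show that the monodromy algebra is tangent to the subvariety. A dimension count then produces endomorphisms.

\item \emph{Conclusion.} Noetherian induction gives part (1), and the other parts follow from it.
\end{enumerate}

\section{Special primes and reduction to fiber powers}

A \emph{curve} in a base domain $B$ is a prime $\fc$ with $\dim B/\fc=1$.

\begin{lemma}[Curve selection]\label{lem:curve}
Let $B$ be a base domain of positive dimension.
\begin{enumerate}[label=(\roman*)]
\item Given countably many nonzero $f_j\in B$, some curve contains none of them.
\item For $x\in\cM(B)$ and $0\ne f\in B$, the algebra $E_x$ is the intersection of the algebras $E_{x\bmod\fc}$ over all curves $\fc\not\ni f$.
\item If $p=0$ in $B$, there is an injective local $k$-algebra map $B\to k'[[t]]$ with $k'\supset k$ algebraically closed.
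\end{enumerate}
\end{lemma}

\begin{proof}
(i) Prime avoidance holds for countably many primes in a complete local ring \cite{SV}. If $\dim B\ge2$, choose $0\neq z\in\fm_B$ outside every height-one prime containing some $f_j$. Divide by a minimal prime over $z$ and use induction.

(ii) If $\alpha\in\End(H_n)\smallsetminus E_x$, choose for each $j\ge0$ a nonzero equation $f_j$ of the locus where $p^j\alpha$ lifts. Apply (i) to $f$ and the $f_j$.

(iii) Complete a discrete valuation ring dominating $B$, and enlarge a coefficient field containing $k$.
\end{proof}

\begin{lemma}[Dimension bound]\label{lem:dim}
For every prime $\fp\subset R$, the right side of \eqref{eq:dim} is an integer and the inequality holds.
\end{lemma}

\begin{proof}
We may assume $s_\fp<n$. The Tate module $T_p$ at the generic point of $C=R/\fp$ has rank $n-s_\fp$. Choose an $E_\fp$-basis $\tau_1,\dots,\tau_e\in T_p$ of $T_p[1/p]$, so that $e$ is the right side of \eqref{eq:dim}. Choose $j$ such that $p^{j-1}T_p$ lies in the span of the $\tau_i$ over the integral endomorphism ring. Let $C'$ be the finite local $C$-domain generated by the coordinates of the $p^j$-torsion points. Let $\mathfrak b\subset C'$ be generated by the coordinates of the $e$ points $\tau_i\bmod p^j$.

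Every $p$-torsion point is obtained from these $e$ points by endomorphisms and formal addition, so its coordinate lies in $\mathfrak b$. The Weierstrass polynomial of $[p](Y)$ is therefore $Y^{p^n}$ modulo $\mathfrak b$. Hence $I_nC'\subset\mathfrak b$, and $\mathfrak b$ is primary to the maximal ideal. Krull's theorem gives $\dim C\le e$.
\end{proof}

Reducing a moving point modulo a prime of $B/p$ at which its height is less than $n$, we obtain
\begin{equation}\label{eq:small}
[E_x:\Qp]<n\qquad\text{for every moving }x.
\end{equation}
Since $[E_x:\Qp]$ divides $n^2$, this forces $E_x=\Qp$ when $n$ is prime.

Let $e_\fp$ be the right side of \eqref{eq:dim} if $p\in\fp$, and that number minus one if $p\notin\fp$. For a prime $\fP\subset T[[u]]$, put $S=T[[u]]/\fP$ and define the \emph{infinitesimal fiber}
\[
\cY(\fP)=\Spf\ \Frac(S)[[\xi]]\big/\bigl(f(u+\xi):f\in\fP\bigr).
\]
Expressions such as $f(u+\xi)$ always denote Taylor expansions, formed with divided derivatives $\partial^{[J]}$. In characteristic zero, the continuous $T$-derivations $S\to\Frac S$ have a commuting basis dual to some of the $u_j$. Exponentiating this basis shows that $\dim\cY(\fP)$ is the dimension of the space of these derivations.

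\begin{lemma}[Criterion for special primes]\label{lem:criterion}
Let $\fp=\fP\cap R$. If $\dim\cY(\fP)\ge e_\fp$, then $\fP$ is special.
\end{lemma}

\begin{proof}
The ring $R/\fp$ is finite over a power series subring $k[[z]]$ or $W[[z]]$ in $e$ variables, and $e\le e_\fp$ by Lemma \ref{lem:dim}. Put $S_0=T/(\fP\cap T)$. Both $S_0[[u]]/(\fp)$ and its quotient $S$ are finite over $S_0[[z]]$. The functions $\zeta_j=z_j(u+\xi)-z_j(u)$ define a finite map from $\cY(\fP)$ to formal affine $e$-space. So the hypothesis gives $e=e_\fp$, and $\fp$ is special. It also shows that the $\zeta_j$ satisfy no formal relation on $\cY(\fP)$.

Let $f$ lie in the kernel of $S_0[[z]]\to S$. Then $f(z+\zeta)$ vanishes on $\cY(\fP)$, so every $\partial^{[J]}f$ lies in the kernel. So does $f(0)=\sum_J(-z)^J\partial^{[J]}f$, whence $f(0)=0$. Applying this to each $\partial^{[J]}f$ gives $f=0$. Thus $\dim S=\dim S_0+e\ge\dim S_0[[u]]/(\fp)$, which proves minimality.
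\end{proof}

A \emph{configuration} of length $N$ consists of a base domain $B$, a map $b:T\to B$, a moving point $x\in\cM(B)$, and distinct points $y_l=g_lx$ for $1\le l\le N$, with $g_l\in\Sn$ and $g_1=1$. Call a prime $\fP\subset T[[u]]$ \emph{crowded} if, for every $N$ and every $f\notin\fP$, some configuration of length $N$ has $(b,y_l)\in V(\fP)\smallsetminus V(f)$ for all $l$. Our main task is to prove that crowded primes are special.

Fix a crowded $\fP$ and put $\fp=\fP\cap R$. In the definition we may take $B$ normal. If $p\in\fP$ we may take $B=k[[t]]$, by Lemma \ref{lem:curve}(i). Write $T_j=T[[u^{(1)},\dots,u^{(j)}]]$.

Given a finite set $\Phi\subset\bigsqcup_jT_j$ and an integer $N$, Ramsey's theorem supplies a configuration of length $N$ with two properties. For $f\in\Phi\cap T_j$, whether $f(b,y_{l_1},\dots,y_{l_j})$ vanishes is independent of $l_1<\dots<l_j$. For $f\in\Phi\cap T_1$, it vanishes exactly when $f\in\fP$. Choose a cofinal ultrafilter on the directed set of pairs $(\Phi,N)$; the words \emph{almost all} refer to it. We obtain primes $\fP_j\subset T_j$, with $\fP_1=\fP$, such that for all $l_1<\dots<l_j$,
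\begin{equation}\label{eq:tower}
f\in\fP_j\iff f(b,y_{l_1},\dots,y_{l_j})=0\text{ for almost all configurations}.
\end{equation}
Put $S_j=T_j/\fP_j$. Increasing maps of index sets induce injections $S_j\to S_{j'}$. The tautological points $y_1,\dots,y_j\in\cM(S_j)$ are distinct, and each has kernel $\fp$. In particular $s_\fp<n$. Since $\fP_j$ is finitely generated, almost every configuration defines a map $S_j\to B$.

\section{Monodromy along a curve}\label{sec:mono}

\subsection{Lie subalgebras of the division algebra}

\begin{lemma}\label{lem:lie}
Every $\Qp$-Lie subalgebra $\fg\subset D$ is reductive. If $\fg$ is simple and $A\subset D$ is the associative subalgebra it generates, then $\fg=[A,A]$.
\end{lemma}

\begin{proof}
The bracket of $\fg$ with its radical consists of nilpotent elements of $D$, so it is zero. Suppose $\fg$ is simple. It has no nonzero nilpotent element, so it is anisotropic. By Kneser's classification \cite[Theorem 6.5]{PR}, $\fg\simeq[A',A']$ for a division algebra $A'$ of some degree $m\ge2$ over its center $F'$.

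Let $F$ be the center of $A$ and $a$ the degree of $A$ over $F$. Over $\overline F$, the Lie algebra $F\fg$ is a product of $j\ge1$ copies of $\mathfrak{sl}_m$ acting faithfully and irreducibly on $\overline F^{\,a}$. Hence $a\ge m^j$. By Tits \cite{Tits}, the Brauer class of $A$ is the image of the central character of this representation under a homomorphism, so it is killed by $m$. Period equals index over $F$, so $a\mid m$. Thus $j=1$, $a=m$ and $F\fg=[A,A]$.

We obtain an embedding $F'\to F$ and a Lie isomorphism $[A',A']\otimes_{F'}F\simeq[A,A]$. After replacing $A'$ by its opposite if necessary, this extends to an algebra isomorphism $A'\otimes_{F'}F\simeq A$ \cite[Chapter X]{Jac}. The image of $A'$ contains $\fg$, so it is all of $A$.
\end{proof}

\subsection{The monodromy algebra}

Let $\DD$ be the linear dual of the rational contravariant Dieudonn\'e module of the universal deformation. It is free of rank $n$ over $R[1/p]$, with an integrable connection and a Hodge hyperplane $\Fil\subset\DD$. Let $V$ be the corresponding $L_0$-space for $H_n$. Then $\End(V)=D\otimes L_0$, with Frobenius $1\otimes\sigma$. On the open unit polydisc there is a horizontal period isomorphism $\Pi:V\otimes\cO\to\DD$ compatible with Frobenius. We use the following standard facts; see \cite{GH} and \cite[Chapter 5]{RZ}.
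\begin{enumerate}[label=(P\arabic*)]
\item The connection identifies the tangent bundle with $\Hom(\Fil,\DD/\Fil)$.
\item The isomorphism $X_x\simeq X_{gx}$ induces a horizontal filtered isomorphism $\phi_g:\DD_x\to\DD_{gx}$, and $\phi_g\Pi(x)=\Pi(gx)g$.
\item If $x$ is defined over the integers of a finite extension of $L_0$, then $E_x$ is the stabilizer in $D$ of the hyperplane $\Pi(x)^{-1}\Fil$.
\end{enumerate}

Let $\cR$ be the Robba ring over $L_0$ in the variable $t$, let $\cE^\dagger$ be its subfield of bounded elements, and let $\cE$ be the completion of $\cE^\dagger$. For $x\in\cM(k[[t]])$, choose a lift $x_0\in\cM(W[[t]])$. Pullback gives a $(\varphi,\nabla)$-module $\DD_x^\dagger$ over $\cE^\dagger$, and $\Pi(x_0)$ identifies $\DD_x^\dagger\otimes\cR$ with $V\otimes\cR$. If $x$ is moving, the slopes of $\End\DD_x^\dagger$ over $\cE$ are $0$ and $\pm1/s_x$.

Let $A_x$ be the centralizer of $E_x$ in $D$, and put $\fg_x=[A_x,A_x]$. We identify $\Lie(D^\times/\mathbf G_m)$ with $[D,D]$.

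\begin{proposition}[Monodromy is determined by endomorphisms]\label{prop:mono}
Let $x\in\cM(k[[t]])$ be moving. The differential Galois group of $\End\DD_x^\dagger$ over $\cE^\dagger$ descends to a connected $\Qp$-subgroup $G\subset D^\times/\mathbf G_m$. Its Lie algebra is simple and equals $\fg_x$.
\end{proposition}

\begin{proof}
The differential Galois group is the common stabilizer of those subspaces of tensor constructions on $D\otimes L_0$ that come from $\nabla$-submodules over $\cE^\dagger$. Frobenius preserves this class of subspaces. So the group is contained in its $\sigma$-conjugate, hence equal to it, and it descends to a group $G$ over $\Qp$. The $G$-stable $\Qp$-subspaces correspond to the $(\varphi,\nabla)$-submodules. Consequently $\Qp$-representations $U$ of $G$ correspond to objects $\underline U$ of the tensor category of $(\varphi,\nabla)$-modules generated by $\End\DD_x^\dagger$, with $\underline U\otimes\cR=U\otimes\cR$.

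The slopes of $\underline U$ over $\cE$ sum to zero, because every unit of $\cR$ lies in $\cE^\dagger$. If they are all equal, then $U$ is trivial, because base change to $\cR$ is fully faithful on unit-root $\varphi$-modules over $\cE^\dagger$ \cite[Theorem 6.3.3]{Ked}. Since $\cE^{\varphi=1}=\Qp$, we also have:
\begin{equation}\label{eq:ideals}
\text{for a finite extension $F/\Qp$, the only $\varphi$-stable ideals of $F\otimes\cE$ are $0$ and $(1)$.}
\end{equation}

If $G$ acts on $U$ through a finite group, the slopes of the tensor powers of $\underline U$ are bounded, hence zero. Thus $G$ is connected. If $U$ is an irreducible representation of a torus quotient, it is a line over a field $F$, and \eqref{eq:ideals} shows that the slope filtration of $\underline U\otimes\cE$ has one step. So $G$ has no nontrivial torus quotient. Its unipotent radical is trivial because $D$ has no nilpotents. Hence $G$ is semisimple, and $G\neq1$ because $\underline D$ has a nonzero slope.

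Suppose $\Lie G$ has distinct simple ideals $\fg_1,\fg_2$. They generate commuting $G$-stable subalgebras $A_1,A_2\subset D$, and $G$ fixes their centers $F_1,F_2$. Since $G$ acts nontrivially on $A_i$, the submodule $\mathfrak u_i\subset\underline{A_i}\otimes\cE$ of slope $-1/s_x$ is nonzero. The algebra $\underline{A_i}\otimes\cE$ is Azumaya over $F_i\otimes\cE$, so by \eqref{eq:ideals} the two-sided ideal generated by $\mathfrak u_i$ contains $1$. But $\mathfrak u_1\mathfrak u_2=0$, since the slope $-2/s_x$ does not occur in $\underline D$. Multiplying the two expressions for $1$ gives $1=0$. Thus $\Lie G$ is simple.

By Lemma \ref{lem:lie}, $\Lie G=[A,A]$, where $A$ is the algebra it generates. The centralizer of $A$ is $D^G$. An element $\alpha\in D$ is fixed by $G$ exactly when $\Pi(x_0)\alpha\Pi(x_0)^{-1}$ is bounded on the open disc, that is, defined over $W[[t]][1/p]$. The Dieudonn\'e functor over $k[[t]]$ is fully faithful \cite{dJ95}, so this means $\alpha\in E_x$. The double centralizer theorem gives $A=A_x$.
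\end{proof}

As $\fg_x$ is perfect, it is also contained in the Lie algebra of the differential Galois group of $\DD^\dagger_x$ itself.

\begin{lemma}[Several curves]\label{lem:several}
For moving $x,x'\in\cM(k[[t]])$ one has $[\fg_x,\fg_{x'}]\ne0$. The Lie algebra $\fg$ generated by any nonempty family of such algebras $\fg_x$ is simple.
\end{lemma}

\begin{proof}
If $\fg_x$ and $\fg_{x'}$ commuted, then $A_{x'}\subset E_x$. This is impossible, because \eqref{eq:small} gives $\dim E_x<n<n^2/\dim E_{x'}=\dim A_{x'}$.

The algebra $\fg$ is perfect and reductive, hence semisimple. It now suffices to show that each $\fg_x$ lies in a single simple ideal. Suppose $\fg=\mathfrak h_1\oplus\mathfrak h_2$ and $\fg_x$ projects nontrivially to both ideals. Let $V_1\otimes V_2$ be an irreducible $\fg$-constituent of $V\otimes\overline L_0$. Nonzero elements of $D$ are invertible, so $\mathfrak h_i$ acts faithfully on $V_i$. Hence $\fg_x$ has a highest weight on $V_1\otimes V_2$ which is a sum of two nonzero dominant weights. But $V\otimes\overline L_0$ is an $A_x$-module, so all its highest weights for $\fg_x$ are fundamental.
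\end{proof}

\section{Serre--Tate translations and rigidity}

Fix $1\le s<n$ and put $r=n-s$. Over $\Spec\,(R/I_s)[1/u_s]$ the universal $p$-divisible group is an extension of an \'etale group of height $r$ by a formal group of height $s$. Let $\Ig$ be the scheme of isomorphisms of these two groups with $(\Qp/\Zp)^r$ and $H_s$. It is a pro-finite \'etale torsor under $\Gamma$, with a commuting action of $\Sn$, where we put
\[
\Gamma=\GL_r(\Zp)\times\Aut(H_s),\qquad \cG=\Hom(\Zp^r,H_s).
\]
The following action is a case of the one in \cite[Section 4]{CS}.

\begin{lemma}[Translations]\label{lem:ST}
The formal group $\cG$ acts on $\Ig$. The action $(a,\tilde y)\mapsto a+\tilde y$ commutes with $\Sn$ and is $\Gamma$-equivariant. If $J$ is a nilpotent ideal in a $k$-algebra $\Lambda$, then every fiber of $\Ig(\Lambda)\to\Ig(\Lambda/J)$ is a torsor under $\cG(J)$.
\end{lemma}

\begin{proof}
The $u_j$ form a $p$-basis of $R/p$, so lifts of a map $R/p\to\Lambda/J$ are given by Taylor expansion. The Kodaira--Spencer map is an isomorphism at the closed point, hence everywhere. By Grothendieck--Messing theory \cite{Mes}, such lifts correspond bijectively to deformations of the associated $p$-divisible group. Thus the lifts of a point of $\Ig(\Lambda/J)$ are the deformations of an extension of $(\Qp/\Zp)^r$ by $H_s$.

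Under Baer sum these form a torsor under the deformations of the split extension. By Serre--Tate theory the latter group is $\cG(J)$, with $a$ corresponding to the pushout of $0\to\Zp^r\to\Qp^r\to(\Qp/\Zp)^r\to0$ along $a$; see \cite[Appendix]{Mes} and \cite[Proposition 2.9]{ChCan}. The construction is functorial in the extension and does not involve the marking.
\end{proof}

Let $\Omega\supset k$ be algebraically closed. Every reduced closed formal subgroup of $\cG_\Omega$ is $p$-divisible. By Dieudonn\'e--Manin it is the image of a homomorphism $H_s^j\to\cG$, so it is defined over $k$. An \emph{arc} is a point with coordinates in $\epsilon\Omega[[\epsilon]]$.

Now let $y$ be a point over a base domain $S$, with $s_y=s$. Take for $\Omega$ an algebraic closure of $\Frac S$, and choose a lift $\tilde y\in\Ig(\Omega)$. The action of $\Aut(\Omega/\Frac S)$ on $\tilde y$ defines a closed subgroup $\Gamma_y\subset\Gamma$. Through $\tilde y$, the ring $\End(X_y)$ acts on $\Zp^r$ and $H_s$, commuting with $\Gamma_y$. Put
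\[
\cG_y=\Hom_{\End(X_y)}(\Zp^r,H_s)_{\mathrm{red}}\subset\cG,\qquad \dim\cG_y=r/[E_y:\Qp].
\]
If $a$ is an arc and $a+\tilde y$ lies over $V(\ker y)$, then all endomorphisms of $X_y$ deform along $a$. Hence $a\in\cG_y$.

\begin{proposition}[Irreducibility]\label{prop:irred}
The only $\Gamma_y$-stable $p$-divisible subgroups of $\cG_y$ are $0$ and $\cG_y$.
\end{proposition}

\begin{proof}
An embedding $S\to k'[[t]]$ preserves $E_y$ and can only shrink $\Gamma_y$. After enlarging $k$ we may therefore assume $S=k[[t]]$. By Galois descent, $\cG_y$ and its stable subgroups give $p$-divisible groups over $k((t))$. The contravariant Dieudonn\'e module of the form of $\cG_y$ is the slope-$1/s$ quotient of $\End_{E_y}(\DD_y^\dagger)\otimes\cE=\underline{A_y}\otimes\cE$. The center has slope zero, so this is also the maximal-slope quotient of $P\otimes\cE$, where $P=\underline{\fg_y}$. By Proposition \ref{prop:mono}, $P$ is irreducible.

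It remains to see that this quotient, of rank $m$ say, is irreducible. We recall the argument from \cite{Tsu}. Let $\widetilde\cE^\dagger\subset\widetilde\cE$ be de Jong's extensions of $\cE^\dagger\subset\cE$ with algebraically closed residue field. By \cite[Propositions 8.1 and 5.5]{dJ98}, the map $\widetilde\cE^\dagger\otimes_{\cE^\dagger}\cE\to\widetilde\cE$ is injective, and the part of maximal slope descends to a submodule of $\widetilde\cE^\dagger\otimes P$. This submodule has a basis of $m$ solutions of $\varphi^s=p$.

Let $Q$ be a nonzero quotient of the maximal-slope quotient. The kernel of $P\to Q$ is a $(\varphi,\nabla)$-submodule, so it vanishes. Hence $\widetilde\cE^\dagger\otimes P\to\widetilde\cE\otimes_\cE Q$ is injective. In the target, the solutions of $\varphi^s=p$ form a $\mathbf Q_{p^s}$-space of dimension $\operatorname{rank}Q$. Therefore $\operatorname{rank}Q\ge m$.
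\end{proof}

The next lemma is a variant of Chai's rigidity theorem \cite{Ch08}. We prove it directly.

\begin{lemma}[Orbits of arcs]\label{lem:rigid}
Let $M\subset\Gamma$ be a closed subgroup, and let $a$ be an arc of $\cG$ fixed by no open subgroup of $M$. Let $\mathcal W\subset\Spf\Omega[[\epsilon]]\times\cG$ be a closed formal subscheme containing the graph of $\gamma a$ for all $\gamma\in M$. Then $\mathcal W\cap\{\epsilon=0\}$ contains a nonzero $p$-divisible subgroup of $\cG$.
\end{lemma}

\begin{proof}
Let $v$ be coordinates on $\cG$. Let $J\subset\Omega[[\epsilon,v]]$ be the ideal of those $f$ with $f(\epsilon,\gamma a(\epsilon))=0$ for all $\gamma$ in some open subgroup of $M$. It is finitely generated, so after shrinking $M$ it is the ideal of all the graphs and is $M$-stable. Put $q=a(\epsilon+\epsilon')-a(\epsilon)$, computed in $\cG$, and consider the automorphism
\[
\theta(\epsilon,v,\epsilon')=(\epsilon+\epsilon',\,v+q,\,\epsilon').
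\]
For $f\in J$ write $\theta^*f=\sum_jf_j\epsilon'^j$. For fixed $j$ and all $\gamma$ near $1$ we have $\gamma q\equiv q$ modulo $\epsilon'^{j+1}$. For such $\gamma$,
\[
(\theta^*f)(\epsilon,\gamma a(\epsilon),\epsilon')\equiv f(\epsilon+\epsilon',\gamma a(\epsilon+\epsilon'))=0\pmod{\epsilon'^{j+1}}.
\]
Hence $f_j\in J$. So $\theta^*$ maps $J[[\epsilon']]$ into itself, and onto itself because the ring is Noetherian.

Each $\theta^{-1}\gamma\theta\gamma^{-1}$ therefore preserves $J[[\epsilon']]$. This map is translation by $\gamma q-q$. Setting $\epsilon=0$, we find that $\mathcal W_0=V(J,\epsilon)$ is stable under translation by the arc $\gamma a-a$, which is nonzero for some $\gamma$. So the stabilizer of $\mathcal W_0$ is a closed formal subgroup of positive dimension. It lies in $\mathcal W_0\subset\mathcal W$ because $0\in\mathcal W_0$. Take its reduced subgroup.
\end{proof}

\section{Crowded primes on the special fiber}

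\begin{theorem}\label{thm:special}
Every crowded prime containing $p$ is special.
\end{theorem}

Let $\fP\ni p$ be crowded, and write $s=s_\fp$, $r=n-s$, $E=E_\fp$ and $e=e_\fp=r/[E:\Qp]$. By Lemma \ref{lem:criterion} it suffices to derive a contradiction from
\begin{equation}\label{eq:assume}
\dim\cY(\fP)<e,
\end{equation}
which we assume throughout this section. Replace $T$ by a ring $k[[b_1,\dots,b_m]]$ surjecting onto $S_0$, and put $N=m+r+1$.

Our configurations are defined over $k[[t]]$, and almost all have $s_x=s$. Put $K=k((t))$. For each configuration choose a lift $\tilde x\in\Ig(K^{\mathrm{sep}})$ of $x$, and set $\tilde y_l=g_l\tilde x$. By \eqref{eq:tower}, $S_N$ embeds in the ultrapower of $\overline K$. Let $\Omega$ be the algebraic closure of $\Frac S_N$ in this ultrapower. The chosen lifts give lifts $\tilde y_l\in\Ig(\Omega)$ of the tautological points, and we write $\eta=(b,\tilde y_1,\dots,\tilde y_N)$.

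The Galois action on $\eta$ defines a closed subgroup of $\Gamma^N$. Let $M_i$ be its intersection with the $i$th factor. It is normal in $\Gamma_{y_i}$.

\subsection{Independence of monodromy}

We need the following uniform finiteness theorem of Lipshitz and Robinson. Let $C\supset k$ be a complete algebraically closed nonarchimedean field, and let $f_1,\dots,f_j\in k[[b',u]]$. Then \emph{the number of isolated points of $\{u:|u|<1,\ f_1(b',u)=\dots=f_j(b',u)=0\}$ is bounded independently of the parameter $b'$ with $|b'|<1$.} Indeed, by quantifier elimination \cite[Theorem 3.8.2]{Lip}, each coordinate projection of the set of isolated points is a subanalytic family of countable subsets of the disc. By \cite[Theorem 1.6]{LR}, each member is a union of boundedly many sets, each a disc minus finitely many discs. A countable set of that form has at most one point.

\begin{lemma}\label{lem:independent}
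No open subgroup of $M_i$ fixes a nonzero arc of $\cG_{y_i}$.
\end{lemma}

\begin{proof}
Let $S'\subset S_N$ be the copy of $S_{N-1}$ that omits the index $i$. Regard $S_N$ as a quotient of $S'[[u]]$, and let $\cY'$ be its infinitesimal fiber. Replace the index $i$ by $j$ consecutive indices and embed $S_{N-1+j}$ in $k'[[t]]$; one field $k'$ serves for all $j$. This gives $j$ distinct points in a single fiber of $\Spec S_N\to\Spec S'$. At each of them the completed fiber is a base change of $\cY'$. For large $j$ they cannot all be isolated, so $\dim\cY'\ge1$. Since $\cY'$ lies in a base change of $\cY(\fP)$, assumption \eqref{eq:assume} gives $e\ge2$.

We next show that there is a constant $c>0$ with
\begin{equation}\label{eq:growth}
\#\operatorname{im}\bigl(M_i\to\GL_r(\mathbf Z/p^j)\bigr)\ge c\,p^{rj}\qquad(j\ge1).
\end{equation}
This is a relative form of the ramification argument of Igusa and Gross \cite{Gro}. Embed $S_N$ in $k'[[t]]$. The ring $S_N\widehat\otimes_{S'}k'[[t]]$ has a section to $k'[[t]]$, whose kernel is not a minimal prime because $\dim\cY'\ge1$. Let $S''$ be its quotient by a minimal prime inside that kernel. Then $S''$ is a quotient of $k'[[t,u]]$ containing both $S_N$ and $k'[[t]]$, and it has a system of parameters $t,z_1,\dots,z_d$ with $d\ge1$.

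Give $k'[[t,z]]$ the valuation $v$ with values in the lexicographically ordered group $\mathbf Z\times\mathbf Z$ which records the order in $t$ and then the order in $z$ of the leading coefficient. Extend $v$ to an algebraic closure of $\Frac S''$. The compositum of $\overline{k'((t))}$ with $k'[[t,z]]$ is the union of the fields $\Frac k'[[t',z]]$, so it has value group $\mathbf Q\times\mathbf Z$. The compositum $\cK$ of $\overline{k'((t))}$ with $S''$ is finite over it. Thus $v(\cK^\times)\subset\mathbf Q\times c_1^{-1}\mathbf Z$ for some integer $c_1$.

Put $\mu=\min_jv(u_j)$. Since $z_1\in(t,u)S''$, we have $0<\mu\le(0,1)$. The nonleading coefficients of the Weierstrass polynomial of $[p](Y)$ generate $(u)$, so some root $w_1$ has $v(w_1)\le\mu$. Choose $w_{j+1}$ with $[p](w_{j+1})=w_j$. Then $0<v(w_{j+1})\le p^{-s}v(w_j)$. As $[p](Y)\equiv Y^{p^n}$ modulo $(u)$, we get $v(w_{j+1})=p^{-n}v(w_j)$ for large $j$. Hence
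\[
v\bigl(w_j^{p^{sj}}\bigr)=(0,c_2p^{-rj})\qquad(j\gg0)
\]
for a rational number $c_2>0$. The element $w_j^{p^{sj}}$ is the coordinate of a point of the \'etale quotient of $X_{y_i}[p^j]$. So it is separable over $\cK$, and its valuation shows that its degree is at least a constant times $p^{rj}$. The Galois group of $\cK$ fixes $\tilde y_l$ for $l\ne i$, so it acts through $M_i$. This proves \eqref{eq:growth}.

Suppose an open subgroup $M'\subset M_i$ fixes a nonzero arc of $\cG_{y_i}$. We may take $M'$ normal in $\Gamma_{y_i}$. By Proposition \ref{prop:irred}, its reduced fixed subgroup is all of $\cG_{y_i}$. Thus each $(\gamma_1,\gamma_2)\in M'$ satisfies $\gamma_2h=h\gamma_1$ for every $E$-linear map $h$ from $\Qp^r$ to $\End(H_s)[1/p]$. Taking $h$ of rank one over $E$ shows that $\gamma_1$ is a scalar in the center $F$ of $E$. The left side of \eqref{eq:growth} is then $O(p^{[F:\Qp]j})$. This is absurd, because $[F:\Qp]\le r/e<r$.
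\end{proof}

\subsection{Excess intersection}

Let $w=(b,\tilde y_1,\dots,\tilde y_N)$ be either a configuration with its lifts or a Galois conjugate of $\eta$. With coordinates $(\beta,a)$ on $\widehat{\mathbf A}^m\times\cG$, define
\[
\cZ_l(w)=V\bigl(f(b+\beta,\,a+\tilde y_l):f\in\fP\bigr),
\]
\[
\cI_i(w)=\bigcap_{l\le i}\cZ_l(w),\qquad \cC_i(w)=\cI_i(w)\cap\{a=0\}.
\]
The coefficients of these equations are regular functions of $w$. Those of $\cC_i(w)$ come from $S_N$.

\begin{lemma}\label{lem:excess}
For $1\le i\le N$ one has $\dim\cI_i(\eta)>\dim\cC_i(\eta)$. The same holds for every Galois conjugate of $\eta$.
\end{lemma}

\begin{proof}
First let $w$ be a configuration factoring through $S_N$. The map $\delta:K\to K[[\epsilon]]$, $t\mapsto t+\epsilon$, extends to $K^{\mathrm{sep}}$. By Lemma \ref{lem:ST}, $\delta\tilde x=q+\tilde x$ for an arc $q$ of $\cG$, and $q\ne0$ because $x$ is moving. Translation commutes with $\Sn$, so
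\[
\delta\tilde y_l=q+\tilde y_l\qquad\text{for every }l.
\]
Let $\cC'\subset\Spf K[[\epsilon,\beta']]$ be defined by $f(\delta b+\beta',\delta y_l)=0$ for $f\in\fP$ and $l\le i$. These equations arise from those of $\cC_i(w)$ by the automorphism of $K[[\epsilon,\beta']]$ that extends $\delta$ and fixes $\epsilon$ and $\beta'$. Hence $\dim\cC'=\dim\cC_i(w)+1$. The map $(\epsilon,\beta')\mapsto(\delta b-b+\beta',q(\epsilon))$ sends $\cC'$ into $\cI_i(w)$, and it is finite since $q\ne0$. Thus $\dim\cI_i(w)>\dim\cC_i(w)$.

An ideal $J$ of a power series ring over an extension of $k$ has dimension at most $d$ exactly when
\[
\fm^j\subset J+(\ell_1,\dots,\ell_d)+\fm^{j+1}
\]
for some $j$ and some $k$-linear forms $\ell_1,\dots,\ell_d$. This is the nonvanishing of a minor in finitely many coefficients of generators of $J$. So for almost all $w$,
\[
\dim\cI_i(\eta)\ge\dim\cI_i(w)>\dim\cC_i(w)\ge\dim\cC_i(\eta).
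\]
Galois conjugation preserves these dimensions.
\end{proof}

\begin{lemma}\label{lem:nosubgroup}
The formal scheme $\cY_i=\cZ_i(\eta)\cap\{\beta=0\}$ contains no nonzero $p$-divisible subgroup of $\cG$.
\end{lemma}

\begin{proof}
Let $\cH\subset\cY_i$ be a $p$-divisible subgroup, with coordinates $h$ defined over $k$. For $f\in\fP$ expand
\[
f(b,h+\tilde y)=\sum_Jf_J(b,\tilde y)h^J,\qquad f_J\in T[[u]]\otimes_R\cO(\Ig).
\]
Each $f_J$ lies in the kernel of $(b,\tilde y_i)$. Since $\Ig$ is pro-\'etale over the height stratum, $\fP$ generates this kernel in the corresponding local ring. Hence $f_J(b,a+\tilde y_i)$ vanishes on $\cY_i$, which says that $\cH+\cY_i\subset\cY_i$.

It follows that $\cY_i$ contains a largest $p$-divisible subgroup $\cH$. It lies in $\cG_{y_i}$ because $\fp\subset\fP$. A Galois automorphism taking $\tilde y_i$ to $\gamma\tilde y_i$ takes $\cY_i$ to $\gamma^{-1}\cY_i$ and fixes $\cH$, so $\cH$ is $\Gamma_{y_i}$-stable. If $\cH\neq0$, Proposition \ref{prop:irred} gives $\dim\cY_i\ge e$. But $\cY_i$ is a base change of $\cY(\fP)$ by Lemma \ref{lem:ST}, so this contradicts \eqref{eq:assume}.
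\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Let $2\le i\le N$. We claim that some $\gamma\in M_i$ satisfies
\[
\dim\cI_i(\gamma\eta)<\dim\cI_{i-1}(\eta).
\]
Here $\gamma$ acts on $\tilde y_i$ alone. It does not change $\cI_1,\dots,\cI_{i-1}$, and $\gamma\eta$ is a Galois conjugate of $\eta$, so the three lemmas above remain valid for it.

By Lemma \ref{lem:excess}, no top-dimensional component of $\cI_{i-1}(\eta)$ lies in $\{a=0\}$. On each such component choose an arc $(\beta,a)$ with $a\ne0$. The set
\[
\{\gamma\in M_i:(\beta,a)\in\cZ_i(\gamma\eta)\}=\{\gamma\in M_i:(\beta,\gamma^{-1}a)\in\cZ_i(\eta)\}
\]
is closed. Suppose it has an interior point. Then there are an arc $a'\ne0$ and an open subgroup $M'\subset M_i$ with $(\beta,\gamma a')\in\cZ_i(\eta)$ for all $\gamma\in M'$. In particular $a'\in\cG_{y_i}$. By Lemma \ref{lem:independent}, we may apply Lemma \ref{lem:rigid} to the preimage of $\cZ_i(\eta)$ under $(\epsilon,v)\mapsto(\beta(\epsilon),v)$. Its fiber at $\epsilon=0$ is $\cY_i$, and we contradict Lemma \ref{lem:nosubgroup}.

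So these finitely many closed sets are nowhere dense. For $\gamma$ outside their union, $\cZ_i(\gamma\eta)$ contains no top-dimensional component of $\cI_{i-1}(\eta)$. This proves the claim.

Apply the claim successively for $i=2,\dots,N$. Since $\dim\cI_1\le m+r=N-1$, we reach a conjugate of $\eta$ with $\dim\cI_N\le0$. This contradicts Lemma \ref{lem:excess}.
\end{proof}

\section{Crowded primes in mixed characteristic}

Let $S$ be a normal base domain of characteristic zero, and let $L$ be the algebraic closure of $L_0$ in $\Frac S$. The rigid generic fiber of $S$ is normal, and its ring of power-bounded functions is $S$ \cite[Section 7, especially Theorem 7.4.1]{dJ95}. So it is connected, and its meromorphic functions form a differential field with constants $L$. For $y=(y_1,\dots,y_i)\in\cM(S)^i$, this field contains the entries of the matrices $\Pi(y_l)$. They generate a Picard--Vessiot extension of $\Frac S$, with group $G_y\subset\GL(V_L)^i$. The following is proved in Appendix \ref{app}.

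\begin{proposition}[Specialization of monodromy]\label{prop:spec}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every horizontal subspace over $\Frac S$ of a tensor construction on the $\DD_{y_l}$ extends to a subbundle over $S[1/p]$. On the generic fiber it is spanned by $\Pi(y)V_0$ for a $G_y$-stable $L$-subspace $V_0$.
\item For every curve $\fc\ni p$ in $S$ there is a map $\rho:S\to k[[t]]$ with kernel $\fc$ such that $G_y$ contains the differential Galois group of $\bigoplus_l\DD^\dagger_{\rho y_l}$ over $\cE^\dagger$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:generic}
Every crowded prime not containing $p$ is special.
\end{theorem}

Fix such a prime $\fP$. Almost all configurations then have characteristic zero.

\subsection{A foliation and its first integrals}

Choose a basis of $\DD$ adapted to $\Fil$, and write $\nabla=d+\Theta$. A configuration gives matrices $\phi_l=\phi_{g_l}$ preserving $\Fil$, with $\phi_1=1$. We regard them as matrices over the ultraproduct of the fields $\Frac B$. Adjoin a matrix $h$ of indeterminates, and put
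\[
\cK_i=\Frac(S_i)(\phi_2,\dots,\phi_i,h),\qquad h_l=\phi_lh,\qquad
\omega_l=h_l^{-1}dh_l+h_l^{-1}\Theta_{y_l}h_l.
\]
Thus $\omega_l$ is the connection form of $\DD_{y_l}$ in the frame $h_l$. Let $\cD_i$ be the finite-dimensional $\cK_i$-space of $W$-derivations of $\cK_i$ that are continuous on $S_i$. Let $\cF_i\subset\cD_i$ be the common kernel of $\omega_1,\dots,\omega_i$.

If $\xi\in\cD_i$ kills $\cK_{i-1}$, then
\begin{equation}\label{eq:KS}
h_i\,\omega_i(\xi)\,h_i^{-1}=(\xi\phi_i)\phi_i^{-1}+\Theta_{y_i}(\xi),
\end{equation}
and the first term on the right preserves $\Fil$. If also $\omega_i(\xi)=0$, then (P1) gives $\xi y_i=0$. It follows that $\xi\phi_i=0$, so $\xi=0$. Thus restriction $\cF_i\to\cF_{i-1}\otimes\cK_i$ is injective, and the dimensions of the $\cF_i$ eventually stabilize. \emph{Fix $i\ge2$ for which restriction is bijective.}

Write $\cK,\cD,\cF$ for $\cK_i,\cD_i,\cF_i$, and $\omega=(\omega_1,\dots,\omega_i)$. Let $\cK^\cF$ be the field of elements killed by $\cF$, and let $\cF'\subset\cD$ be the space of derivations killing $\cK^\cF$. Using the frames $h_l$, view
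\[
\fH=\omega(\cF')\subset\bigoplus_{l\le i}\End(\DD_{y_l})\otimes\cK.
\]

\begin{lemma}\label{lem:horizontal}
The subspace $\fH$ is horizontal.
\end{lemma}

\begin{proof}
Integrability says that
\[
\zeta\,\omega(\xi)-\xi\,\omega(\zeta)+[\omega(\zeta),\omega(\xi)]=\omega([\zeta,\xi])\qquad(\zeta,\xi\in\cD).
\]
Taking $\xi\in\cF$ shows that $\omega(\cD)$ is stable under $\cF$, so its reduced echelon basis has entries in $\cK^\cF$. Hence $\cD$ is spanned by derivations $\zeta$ for which $\omega(\zeta)$ has entries in $\cK^\cF$. For such $\zeta$ the identity gives $[\zeta,\cF]\subset\cF$. Therefore $\zeta$ preserves $\cK^\cF$, and $[\zeta,\cF']\subset\cF'$. For $\xi\in\cF'$ the identity now reads
\[
\nabla_\zeta\,\omega(\xi)=\zeta\,\omega(\xi)+[\omega(\zeta),\omega(\xi)]=\omega([\zeta,\xi])\in\fH.\qedhere
\]
\end{proof}

In particular, in the fixed bases of the $\DD_{y_l}$, the space $\fH$ is stable under all $S_i$-linear derivations. So it is defined over the algebraic closure of $\Frac S_i$ in $\cK$, which is a finite extension. Let $S$ be the normalization of $S_i$ in that extension. By Proposition \ref{prop:spec}(i), $\fH$ extends to a subbundle over $S[1/p]$, corresponding to a $G_y$-stable subspace $\fH_0\subset(D\otimes L)^i$.

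\begin{lemma}\label{lem:diagonal}
There are a moving point $\bar x\in\cM(k[[t]])$ and $g_1,\dots,g_i\in\Sn$ such that
\[
\mathfrak d=\{(g_l\alpha g_l^{-1})_{l\le i}:\alpha\in\fg_{\bar x}\}
\]
lies in both $\fH_0$ and $\Lie G_y$.
\end{lemma}

\begin{proof}
Choose finitely many $f_j\in\cK^\cF$ whose differentials are independent and cut out $\cF'$. Each $df_j$ vanishes on $\ker\omega$, so it is a linear combination of entries of $\omega$. Spread these facts out over a finitely generated $S[1/p]$-algebra $S^\sharp\subset\cK$. We may arrange that its module of continuous differentials is free, that the $df_j$ are part of a basis, and that $\omega$ maps their common kernel into the subbundle $\fH$. Almost every configuration defines a map $S^\sharp\to\Frac(B)(h)$. Fix one. It maps $S$ into $B$, since $B$ is normal.

As $x$ is moving, Lemma \ref{lem:curve} gives a curve in $B$, containing $p$, along which $x$ specializes to a moving point $\bar x$. By Propositions \ref{prop:mono} and \ref{prop:spec}(ii), applied to $B$ and to $S$, we have $\fg_{\bar x}\subset\Lie G_x$ and $\mathfrak d\subset\Lie G_y$.

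Over $\Frac(B)(h)$ the $\phi_l$ are horizontal, so every $\omega_l$ specializes to $\omega_1$. Let $K'$ be the Picard--Vessiot field of $x$, and put $h'=\Pi(x)^{-1}h$. Then $\omega_1=h'^{-1}dh'$. Hence the specialization of $f_j$ is a rational function of $h'$ with constant coefficients. It is fixed by $G_x$, which acts on $h'$ by left translations. So for $\alpha\in\Lie G_x$ it is killed by the $K'$-linear derivation $\xi_\alpha$ with $\xi_\alpha h'=\alpha h'$.

Therefore $\omega(\xi_\alpha)$ lies in the specialization of $\fH$. By (P2), its $l$th component is the endomorphism $\Pi(y_l)g_l\alpha g_l^{-1}\Pi(y_l)^{-1}$. Thus $\mathfrak d\subset\fH_0$.
\end{proof}

\subsection{The dimension count}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The map $S_{i-1}\to S_i$ is not finite. Otherwise each coordinate of $y_i$ would satisfy a monic equation over $S_{i-1}$. By \eqref{eq:tower}, all the distinct points $y_l$ with $l\ge i$ would satisfy the same equations, which is impossible in a domain.

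So the closed fiber of $\Spec S_i\to\Spec S_{i-1}$ has dimension $d_0\ge1$. Through $y_i$ it is a closed subscheme of $\Spec R/p$. Each curve in it gives a moving point $\beta\in\cM(k[[t]])$, along which $y_1,\dots,y_{i-1}$ vanish. Proposition \ref{prop:spec}(ii) gives $0^{i-1}\times\fg_\beta\subset\Lie G_y$.

Let $\fg\subset D$ be generated by $\fg_{g_i\bar x}$ and all the $\fg_\beta$. By Lemmas \ref{lem:several} and \ref{lem:lie}, $\fg$ is simple and equals $[A,A]$, where $A$ is the algebra it generates. The space $\{\alpha\in\fg:(0,\dots,0,\alpha)\in\fH_0\}$ is an ideal of $\fg$, because $\fH_0$ is stable under $\mathfrak d$ and under each $0^{i-1}\times\fg_\beta$. Since $\mathfrak d\subset\fH_0$, this ideal contains $[\fg_\beta,\fg_{g_i\bar x}]\ne0$. Hence
\begin{equation}\label{eq:contains}
0^{i-1}\times\fg\subset\fH_0.
\end{equation}

Let $F$ be the center of $A$ and $E'$ its centralizer in $D$. Let $a\ge2$ and $a'$ be the degrees of $A$ and $E'$ over $F$, so that $n=aa'[F:\Qp]$. Let $d$ be the dimension of the space of continuous $S_{i-1}$-derivations $S_i\to\Frac S_i$. We bound $d$ from both sides.

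The ring $S_i$ is finite over a power series ring in $d_0$ variables over $S_{i-1}$, so $d\le d_0$. We have $E'\subset E_\beta$ for every $\beta$. Lemmas \ref{lem:curve}(ii) and \ref{lem:dim}, applied to a largest component of the closed fiber, give
\begin{equation}\label{eq:upper}
d\le d_0<n/[E':\Qp]=a/a'.
\end{equation}

Next consider the natural map
\[
\fH\cap\bigl(0^{i-1}\times\End\DD_{y_i}\bigr)\longrightarrow\Hom(\Fil,\DD_{y_i}/\Fil).
\]
Over $\cK$, an element of the source is $\omega(\xi)$ with $\omega_l(\xi)=0$ for $l<i$. By the choice of $i$, we can subtract an element of $\cF$ and assume that $\xi$ kills $\cK_{i-1}$. By \eqref{eq:KS}, the image then depends only on $\xi|_{S_i}$. So the map has rank at most $d$ generically, and hence at every closed point $z$ of $\Spec S[1/p]$.

At such a point, let $\ell$ be a linear form on $V\otimes\overline L_0$ defining the Hodge hyperplane of $y_i(z)$. Decompose $\ell=\sum_\tau\ell_\tau$ according to the embeddings of $F$, and let $\nu$ be the number of nonzero terms. Since $\fg\otimes\overline L_0=\prod_\tau\mathfrak{sl}_a$ acts through standard representations, the space $\ell\cdot(\fg\otimes\overline L_0)$ has dimension at least $\nu a$. By \eqref{eq:contains},
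\begin{equation}\label{eq:lower}
\nu a-1\le d.
\end{equation}

As $a\ge2$, the bounds \eqref{eq:upper} and \eqref{eq:lower} force $\nu=a'=1$ and $d=a-1$. So $F$ preserves the Hodge hyperplane at every $z$. By (P3) and Lemma \ref{lem:curve}(ii), $F\subset E_\fp$. Finally, restriction along $(b,y_i):S_1\to S_i$ is injective on $S_{i-1}$-derivations. Therefore
\[
\dim\cY(\fP)\ge d=n/[F:\Qp]-1\ge e_\fp,
\]
and Lemma \ref{lem:criterion} applies.
\end{proof}

\section{Orbit intersections, radical ideals and invariant primes}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Use Noetherian induction on $Z$. We may assume $Z=V(\fP)$ is irreducible. If $\fP$ is special, take $Z_1=Z$. Otherwise $\fP$ is not crowded, by Theorems \ref{thm:special} and \ref{thm:generic}. So there is an $f\notin\fP$ such that the number of orbit points in $Z\smallsetminus V(f)$ is bounded independently of $B$, $b$ and $x$. Apply the induction hypothesis to $Z\cap V(f)$.

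(2) An irreducible component $Z$ of the closure is the closure of the sections $gx$, $g\in\Sigma$, that it contains. Apply (1) with $T=B$ and $b=\mathrm{id}$. Then $Z$ is the union of the $Z_j$ and finitely many of these sections, so it equals one of them.

(3) The radical lies in $I_s$, since $I_s$ is an invariant prime. Apply (1) with $T=W$ and $Z=V(I)$, obtaining $N$ and $Z_j=V(\fp_j)$. Suppose a prime $\mathfrak q$ contains $g^*I$ for all $g\in\Sigma$ but does not contain $I_s$. The tautological point $x$ over $R/\mathfrak q$ is moving, and $gx\in Z$ for all $g\in\Sigma$.

If $gx\in Z_j$, then $\fp_j$ contains $I$ but not $I_s$, so it is not a height ideal. Hence
\begin{equation}\label{eq:exception}
E_{\fp_j}\ne\Qp,\qquad g^{-1}E_{\fp_j}g\subset E_x.
\end{equation}
The remaining elements of $\Sigma$ lie in at most $N$ cosets $gE_x^\times$.

If $n$ is prime, then $E_x=\Qp$ and \eqref{eq:exception} never holds, so $N(I)=N+1$ works. In general $E_x\ne D$ by \eqref{eq:small}, while the conjugates of a noncentral element generate $D$. So each condition \eqref{eq:exception}, like each coset, confines $g$ to a proper Zariski closed cone in $D$. Thus $\Qp^\times\Sigma$ is not dense.
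\end{proof}

\begin{proposition}[The special subvarieties are necessary]\label{prop:necessary}
For a prime $\fp\subset R$, the stabilizer of $\fp$ acts on $R/\fp$ through an infinite group if and only if $\fp$ is special and its tautological point is moving. When $T=W$, every such $V(\fp)\subset Z$ lies in one of the $Z_j$ of Theorem \ref{thm:main}(1).
\end{proposition}

\begin{proof}
If the group is infinite, then $R/\fp$ is not finite over $W$, so the tautological point $x$ is moving. Infinitely many points $gx$ have kernel $\fp$. Hence $\fp$ is crowded and therefore special. For the same reason, $V(\fp)\subset Z$ implies that $\fp$ lies in some $Z_j$.

Conversely, let $\fp$ be special with $x$ moving. By Lemma \ref{lem:dim}, $V(\fp)$ is an irreducible component of the locus in $V(I_{s_\fp})$ where $\End(X_x)$ lifts. Let $A$ be the centralizer of $E_\fp$. The group $\Sn\cap A$ preserves that locus, so a subgroup of finite index stabilizes $\fp$. The elements acting trivially lie in $E_\fp$, and $\dim E_\fp<n<\dim A$.
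\end{proof}

\begin{remark}[The invariant primes]
Let $\fp\ne I_n$ be stable under an open subgroup $U$. Then $E_\fp$ is normalized by $U$, hence by $D^\times$. Its dimension is at most $n$, so $E_\fp=\Qp$. Thus $U$ acts through an infinite group, $\fp$ is special, and $\fp=I_{s_\fp}$. For a stable prime of $W(\mathbf F_{p^n})[[u]]$, apply this to a minimal prime over its extension to $R$. The minimal primes of a stable radical ideal have open stabilizers, so that ideal is also a height ideal. This is the classification of \cite{Ma,OpenAI}, from which the Hovey--Strickland conjecture follows by \cite[Theorem 4.9]{BHN}.
\end{remark}

\begin{remark}[The hypothesis on $x$ is necessary]
Let $n\ge3$, and let $x\in\cM(W)$ be the point $u=0$, which is not moving. The period map is \'etale, equivariant and defined over $\mathbf Q_{p^n}$, and $D^\times$ acts transitively on $\mathbf P^{n-1}(\mathbf Q_{p^n})$. So $\Sn x$ is open in $(pW(\mathbf F_{p^n}))^{n-1}$, and $V(u_1)$ is the closure of a subset of this orbit. It is not special, since its dimension $n-1$ does not divide $n$. Parts (1) and (2) of Theorem \ref{thm:main} therefore fail for this point.
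\end{remark}

\appendix
\section{Boundary annuli and specialization of monodromy}\label{app}

We prove Proposition \ref{prop:spec}.

(i) A horizontal subspace is spanned over the Picard--Vessiot field by $\Pi(y)V_0$ for a $G_y$-stable subspace $V_0$, and every stable $V_0$ arises in this way. Let $P$ be the saturated submodule over $S[1/p]$ that the horizontal subspace defines. On the connected normal generic fiber, $P$ and $\Pi(y)V_0$ generate saturated subsheaves that agree generically, so they are equal. The generic fiber and $\Spec S[1/p]$ have the same closed points and completed local rings \cite[Lemma 7.1.9]{dJ95}. Hence $P$ is a subbundle.

(ii) We first lift the curve to an annulus. Choose a prime $\mathfrak q\subset\fc$ with $p\notin\mathfrak q$ and $\dim S/\mathfrak q=2$. Epp's theorem \cite{Epp} says that an extension of discrete valuation rings acquires ramification index one after a finite extension of the smaller ring, provided the largest perfect subfield of the larger residue field is separable algebraic over the smaller one. Here that subfield is $k$. So there are a finite extension $L'/L$, with uniformizer $\pi$, a normal finite extension $S'$ of $S/\mathfrak q$ containing $\cO_{L'}$, and a prime $\fc'$ over $\fc$ such that $\pi$ is a uniformizer of $S'_{\fc'}$. Let $\rho:S'\to k[[t]]$ be given by the normalization of $S'/\fc'$.

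Choose $z_0\in\fm_{S'}$ such that $\rho(z_0)$ is not a $p$th power. Choose $z_1\in\fm_{S'}$ lying in exactly those minimal primes over $\pi$ that do not contain $z_0$, and put $z=z_0+z_1^p$. Then $\cO_{L'}[[z]]\to S'$ is finite, and it is \'etale at $\fc'$. A lift of $\rho(z)$ to $t\cO_{L'}[[t]]$ maps $\cO_{L'}[[z]]$ to the ring of integers of $\cE^\dagger_{L'}=\cE^\dagger\otimes_{L_0}L'$. That ring is a Henselian discrete valuation ring with residue field $k((t))$. So the map extends to a lift $\tilde\rho:S'\to\cO_{\cE^\dagger_{L'}}$ of $\rho$. The images of finitely many module generators of $S'$ converge on a common annulus $\lambda<|t|<1$. Thus $\tilde\rho$ is induced by a map from this annulus to the generic fiber.

Next we claim that $\Pi(u)\Pi(u')^{-1}$ is bounded on $\{|u-u'|\le\varepsilon\}$ for every $\varepsilon<1$. For $\varepsilon\le|p|$ this holds because the matrix is the Taylor series of a connection preserving a lattice. Compatibility with Frobenius gives
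\[
\Pi(u)\Pi(u')^{-1}=\Phi(u)\,\Pi^\sigma(u^p)\,\Pi^\sigma(u'^p)^{-1}\,\Phi(u')^{-1},\qquad\Phi\in\GL_n(R[1/p]).
\]
Since $|u^p-u'^p|\le\max(|p|\varepsilon,\varepsilon^p)$, finitely many iterations prove the claim.

Let $y_{l,0}\in\cM(W[[t]])$ lift $\rho y_l$. The difference $\tilde\rho y_l-y_{l,0}$ has Gauss norm less than $1$, so it is bounded by some $\varepsilon<1$ on a thinner annulus. By the claim,
\[
\Pi(\tilde\rho y_l)\,\Pi(y_{l,0})^{-1}\in\GL_n(\cE^\dagger_{L'}).
\]

By Chevalley's theorem, $G_y$ is the stabilizer of a subspace $V_0$ of a tensor construction. Pulling back the subbundle of (i) to the annulus shows that the span of $\Pi(\tilde\rho y)V_0$ is defined over $\cE^\dagger_{L'}$. By the last display, so is the span of $(\Pi(y_{l,0}))_lV_0$. Differential Galois groups commute with finite extension of the constants. Hence the group of $\bigoplus_l\DD^\dagger_{\rho y_l}$ stabilizes $V_0$, and it is contained in $G_y$.\qed

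\begin{thebibliography}{99}
\small
\bibitem{AV} D. Abramovich and J. F. Voloch, \emph{Toward a proof of the Mordell--Lang conjecture in characteristic $p$}, Internat. Math. Res. Notices (1992).
\bibitem{BHN} T. Barthel, D. Heard and N. Naumann, \emph{On conjectures of Hovey--Strickland and Chai}, Selecta Math. 28 (2022).
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem{Bui} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}, Ann. of Math. 136 (1992).
\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).
\bibitem{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{Ch96} C.-L. Chai, \emph{The group action on the closed fiber of the Lubin--Tate moduli space}, Duke Math. J. 82 (1996).
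\bibitem{ChCan} C.-L. Chai, \emph{Canonical coordinates on leaves of $p$-divisible groups: the two-slope case}, preprint.
\bibitem{Ch08} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008).
\bibitem{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
\bibitem{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem{dJ98} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).
\bibitem{Epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973); see also the Stacks Project, Tag 09F9.
\bibitem{Gro} B. Gross, \emph{Ramification in $p$-adic Lie extensions}, Ast\'erisque 65 (1979).
\bibitem{GH} B. Gross and M. Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
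\bibitem{Hru} E. Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Jac} N. Jacobson, \emph{Lie Algebras}, Interscience, 1962.
\bibitem{Ked} K. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem{Lip} L. Lipshitz, \emph{Rigid subanalytic sets}, Amer. J. Math. 115 (1993).
\bibitem{LR} L. Lipshitz and Z. Robinson, \emph{One-dimensional fibers of rigid subanalytic sets}, J. Symbolic Logic 63 (1998).
\bibitem{Ma} C. Ma, \emph{Invariant primes in Lubin--Tate space and Hovey--Strickland at every height}, arXiv:2610.10072.
\bibitem{Mes} W. Messing, \emph{The Crystals Associated to Barsotti--Tate Groups}, Lecture Notes in Math. 264, Springer, 1972.
\bibitem{OpenAI} OpenAI, \emph{Stabilizer orbits and thick tensor ideals of dualizable $K(n)$-local spectra}, preprint, 2026, github.com/openai/math.
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.
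\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period Spaces for $p$-divisible Groups}, Ann. of Math. Stud. 141, 1996.
\bibitem{Serre} J.-P. Serre, \emph{Sur les groupes de Galois attach\'es aux groupes $p$-divisibles}, Proc. Conf. Local Fields (Driebergen), Springer, 1967.
\bibitem{SV} R. Y. Sharp and P. V\'amos, \emph{Baire's category theorem and prime avoidance in complete local rings}, Arch. Math. 44 (1985).
\bibitem{Tits} J. Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. 247 (1971).
\bibitem{Tsu} N. Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. 231 (2023).
\end{thebibliography}

\end{document}
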